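# Maps from nuclear C\*-algebras to AF algebras with divisible dimension group

Claude

*Autonomous unpublished manuscript*

*Abstract.* Let $A$ be a unital separable nuclear C\*-algebra whose quotients satisfy the UCT, and let $B$ be a unital AF algebra with divisible dimension group. We show that the Cuntz semigroup classifies unital homomorphisms $A\to B$. Neither algebra need be simple, and no trace need be faithful. If $A$ has real rank zero, the invariant is just a positive homomorphism of $K_0$-groups, as it is when $A$ is AF.

By Elliott's theorem [E], homomorphisms between AF algebras amount to positive homomorphisms between dimension groups. This allows Handelman [H] to study which AF algebras map into which others by working entirely with ordered groups. He shows that one cannot always reduce to simple dimension groups with finitely many pure traces, although divisibility permits such a reduction in the simple case. Once the domain is not AF, there has been no comparable dictionary.

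**QUESTIONS.** Let $A$ be a nuclear C\*-algebra and $B$ an AF algebra.

(a) When does $A$ embed in $B$?

(b) When are two homomorphisms $A\to B$ approximately unitarily equivalent?

We answer both questions when $K_0(B)$ is divisible, subject to the universal coefficient theorem (UCT). A *morphism* of Cuntz semigroups preserves zero, addition, order, compact containment and suprema of increasing sequences [CEI]. It is *unital* if it sends $[1]$ to $[1]$, and *faithful* if it sends only zero to zero.

**THEOREM A.** *Let $A$ be a unital separable nuclear C\*-algebra all of whose quotients satisfy the UCT. Let $B$ be a unital AF algebra with $K_0(B)$ divisible. Then every unital morphism $\mathrm{Cu}(A)\to\mathrm{Cu}(B)$ is induced by a unital homomorphism $A\to B$, unique up to approximate unitary equivalence.*

In particular, two homomorphisms are approximately unitarily equivalent as soon as this holds for their values at each single positive matrix over $A$.

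Earlier classifications restrict one side or the other severely. For arbitrary $B$, the domain has been essentially one-dimensional. The main result is Robert's [R], extending [CE], for limits of one-dimensional NCCW complexes with trivial $K_1$. For general $A$, the codomain has been simple. Schafhauser [S1] classified embeddings into simple AF algebras with unique trace and divisible $K_0$. This is the closest predecessor of Theorem A, and we use it. It was extended to simple $\mathcal Z$-stable codomains in [CGSTW]; see also [HW]. In these results every nonzero element has full image. Gabe [G] allows general ideal structure, but for $\mathcal O_\infty$-stable maps, where traces play no role. The survey [S2] describes how little was known between these extremes.

The proof reduces to one codomain, an ultrapower whose $K_0$-group is totally ordered. A morphism then determines a chain of ideals of $A$, possibly a Cantor set, with one trace attached to each gap. We cut the chain into finitely many steps, each a gap or very short. A short step costs a small error, but the number of steps is uncontrolled. The main point is to put these errors in mutually orthogonal places, so that they do not accumulate.

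Throughout, $A$ is as in Theorem A. Its subquotients and their hereditary subalgebras then also satisfy the UCT. We write $\mathcal Q$ for the universal UHF algebra, $\mathcal K$ for the compact operators, and $\varphi_*$ for $K_0(\varphi)$. Homomorphisms need not be unital unless so stated. Maps are applied entrywise to matrices. A map defined on $A/I$, or on its $K_0$-group, is also regarded as defined on $A$, or on $K_0(A)$.

Sections 1 and 2 collect the tools. Sections 3 to 5 analyse the chain of ideals. Uniqueness and existence for the ultrapower are proved in Sections 6 and 7. Theorem A follows in Section 8, and Section 9 gives consequences.

## 1 Preliminaries

A representation $\sigma$ of $A$ on a separable Hilbert space is *ample* if its unital extension to the forced unitization $A^+$ is faithful and has no nonzero compact operators in its range. For unital $D$, we also write $\sigma$ for $1\otimes\sigma$ acting on $\ell^2(D)$.

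If $\sigma$ is ample and $L$ is a representation on a countably generated Hilbert $D$-module, then $L\oplus\sigma$ is approximately unitarily equivalent to $\sigma$, by unitaries which intertwine modulo compacts. This is Kasparov's theorem [K], and Voiculescu's theorem when $D=\mathbf C$.

**LEMMA 1.1.** *Let $D$ be unital, with $K_1(D)=0$ and $K_0(D)$ divisible.*

*(a) If $\sigma$ is ample, every homomorphism $y:K_0(A)\to K_0(D)$ is induced by a Cuntz pair $(\rho,\sigma)$. That is, $\rho$ is a representation on $\ell^2(D)$ and $\rho-\sigma$ takes compact values.*

*(b) If $\sigma$ is ample and $\varphi,\psi:A\to D$ agree on $K_0$, then $\varphi\oplus\sigma$ and $\psi\oplus\sigma$ are approximately unitarily equivalent by unitaries of the form $1+\text{compact}$.*

*(c) Let $I$ be an ideal, and let $L$ represent $A$ on a countably generated Hilbert $D$-module $\mathcal E$, with $L(I)$ compact. Suppose that the composite $K_1(A/I)\to K_0(I)\to K_0(D)$ is zero. If $\sigma$ is ample for $A/I$, there is a unitary $U:\mathcal E\oplus\ell^2(D)\to\ell^2(D)$ such that $U(L\oplus\sigma)U^*-\sigma$ takes compact values.*

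*Proof.* The UCT [RS] gives
$$KK(A,D)=\mathrm{Hom}(K_0(A),K_0(D)),\qquad KK^1(A/I,D)=\mathrm{Hom}(K_1(A/I),K_0(D)).$$
So (b) is the stable uniqueness theorem of Dadarlat and Eilers [DE, §3]. In (c), the Busby invariant of $L$ has class zero, and $\sigma$ absorbs trivial extensions.

For (a), write $y=[\varphi,\psi]$ and put $\theta=(\varphi\oplus\psi)^\infty\oplus\sigma$. Both $\varphi\oplus\theta$ and $\psi\oplus\theta$ are unitarily equivalent to $\theta$, so $y=[u\theta u^*,\theta]$ for some unitary $u$. After conjugating, $\theta-\sigma$ is compact. Then $[u\sigma u^*,\sigma]=[\sigma,\theta]+y+[\theta,\sigma]=y$. •

We use three further published results. Fix a free ultrafilter $\omega$.

**THEOREM 1.2** (Schafhauser [S1, Theorem A and Proposition 4.3]). *Let $C$ be separable and nuclear and satisfy the UCT.*

*(a) If $C$ has a faithful tracial state, it admits a trace-preserving embedding into a simple unital AF algebra with unique trace.*

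*(b) If $C$ is unital, two unital homomorphisms $C\to\mathcal Q_\omega$ which agree on $K_0$ and induce the same faithful trace are unitarily equivalent.*

**THEOREM 1.3** (Blanchard [Bl]). *A unital separable nuclear continuous field over a compact metric space $X$ embeds unitally and $C(X)$-linearly in $C(X,\mathcal O_2)$.*

**THEOREM 1.4** ([CE], [R]). *If $C$ is unital of stable rank one, then $\mathrm{Cu}$ gives a bijection from approximate unitary equivalence classes of unital homomorphisms $C[0,1]\to C$ to unital morphisms.*

## 2 Maps into the ultrapower

Put $M=(\mathcal Q\otimes\mathcal K)_\omega$. It has real rank zero and stable rank one. Its projections are classified by their *rank*, an arbitrary nonnegative element of the ordered field $K=K_0(M)$, the ultrapower of $\mathbf Q$. Every countable subset of $M$ lies in a corner, and every nonzero corner is isomorphic to $\mathcal Q_\omega$.

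Ideals of $M$ correspond to convex subgroups of $K$, and we use the same letter for both. For $k>0$, write $l\prec k$ if $nl<k$ for all $n\in\mathbf N$. Let $J_k$ be the convex subgroup generated by $k$, and let $J_k^-=\{l:|l|\prec k\}$. Then $J_k/J_k^-\cong\mathbf R$. If $p$ has rank $k$, then $D=pMp$ has $K_0(D)=J_k$ and $K_1(D)=0$, so Lemma 1.1 applies.

The elements of $\mathrm{Cu}(M/J)$ are the countably generated initial intervals of $(K/J)^+$. The compact elements are the intervals $[0,l]$, which we identify with $l$. Thus $x\ll y$ means that $x\le l\le y$ for some $l$.

By *saturation* we mean Kirchberg's $\varepsilon$-test [Ki, Lemma A.1]: countably many norm conditions on bounded unknowns in $M$ can be met exactly if any finitely many can be met approximately. Bounds on ranks are such conditions. For example, a positive $x$ is Cuntz below a projection $p$ exactly when it is a limit of elements $w^*w$ with $w\in pM$. Likewise, countably many inequalities in $K$ can be satisfied if any finitely many can.

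Write $\sim$ for unitary equivalence of homomorphisms $A\to M$, by unitaries of $M^+$. By saturation it coincides with approximate unitary equivalence. Direct sums are defined up to $\sim$.

Call $\gamma:A\to M$ *$(I,k)$-large* if $\gamma^{-1}(J_k)\subseteq I$. Let $p$ have rank $k$, put $D=pMp$, and let $\sigma$ be a representation on $\ell^2$. A *copy of $\sigma$ in $\gamma$ over $p$* is a sequence $v_i\in Mp$ with
$$v_i^*v_j=\delta_{ij}p,\qquad \gamma(a)v_j=\sum_i v_i\sigma_{ij}(a).$$
It gives an embedding $\iota:D\otimes\mathcal K\to M$, $x\otimes e_{ij}\mapsto v_ixv_j^*$, such that
$$\gamma(a)\iota(x)=\iota(\sigma(a)x).\tag{1}$$

**LEMMA 2.1.** *An $(I,k)$-large homomorphism contains a copy over $p$ of every separable representation $\sigma$ of $A/I$. The copy may be taken orthogonal to any given projection in $J_k$.*

*Proof.* Extend $\gamma$ to $A^+$, sending the new unit to a projection of rank $\succ k+\operatorname{rank}\gamma(1)$. It is still $(I,k)$-large.

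Let $f$ be a pure state of $A^+/I$ and $r\in J_k$ a projection. By excision [AAP], there is a positive contraction $c\in A^+$ with $f(c)=1$ and $cac\approx f(a)c^2$ on a given finite set. The element $(1-r)\gamma(c)(1-r)$ has norm one modulo $J_k$. Its spectral subalgebras near $1$ therefore contain projections of rank $k$. This gives $w$ with $w^*w=p$, $rw=0$ and $\gamma(c)w\approx w$. Hence $w^*\gamma(a)w\approx f(a)p$.

Repeating this with larger $r$, we obtain, for pure states $f_1,\dots,f_n$, elements $w_l$ with
$$w_l^*\gamma(a)w_{l'}\approx\delta_{ll'}f_l(a)p.$$
Each finite corner of $(\sigma_{ij})$ is a pointwise limit of maps $a\mapsto\big(\sum_l f_l(b_{il}^*ab_{jl})\big)_{ij}$. Taking $v_j=\sum_l\gamma(b_{jl})w_l$, we get $v_i^*\gamma(a)v_j\approx\sigma_{ij}(a)p$. A sufficiently large initial $r$ also gives the required orthogonality approximately.

Saturation makes these relations exact for all $i,j,a$. The series for $\gamma(a)v_j$ follows from $\sum_i|\sigma_{ij}(a)|^2=\sigma_{jj}(a^*a)$. •

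**LEMMA 2.2.** *Let $\gamma$ be $(I,k)$-large.*

*(a) Every homomorphism $\rho:A/I\to J_k$ is a direct summand of $\gamma$.*

*(b) Suppose that $\gamma(I)=0$, and let $y:K_0(A/I)\to J_k$. There is a homomorphism $\gamma^y$ of $A/I$, congruent to $\gamma$ modulo $J_k$, with $\gamma^y_*=\gamma_*+y$.*

*(c) Let $\varphi,\psi:A\to J_k$ agree on $K_0$. Suppose that $A$ and $A/I$ have ample representations $\pi$ and $\sigma$ which are within $\delta$ on a finite set $F$. Then some conjugate of $\varphi\oplus\gamma$ is within $3\delta$ of $\psi\oplus\gamma$ on $F$. If $I=0$, then $\varphi\oplus\gamma\sim\psi\oplus\gamma$.*

*Proof.* Choose $p$ generating $J_k$ and dominating the relevant units.

(a) Kasparov's theorem gives isometries $\rho(1)D\to\ell^2(D)$ which approximately intertwine $\rho$ with an ample representation of $A/I$. Compose them with a copy of the latter in $\gamma$ and saturate.

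(b) Take the pair $(\rho,\sigma)$ from Lemma 1.1(a) for $A/I$, and put $\gamma^y=\gamma+\iota(\rho-\sigma)$. By (1) this is a homomorphism, with the stated map on $K_0$.

(c) Lemma 1.1(b) gives $w\in1+\text{compact}$ conjugating $\varphi\oplus\pi$ to within $\delta$ of $\psi\oplus\pi$ on $F$. It conjugates $\varphi\oplus\sigma$ to within $3\delta$ of $\psi\oplus\sigma$. Take $\gamma$, and a copy of $\sigma$ in it, orthogonal to $p$. Extend $\iota$ by adjoining $v_0=p$. By (1), the unitary $1+\iota(w-1)$ works. When $I=0$, take $\pi=\sigma$. •

**LEMMA 2.3.** *Suppose that $A/I$ is quasidiagonal and $0<k\prec l$.*

*(a) There is an $(I,k)$-large homomorphism $\gamma$ with $\gamma(I)=0$ and $\operatorname{rank}\gamma(1)\le l$.*

*(b) Suppose that $\varphi,\psi:A\to M$ agree on $I$ and map it into $J_k$. Suppose also that they share a copy, over a projection $p$ of rank $k$, of an ample representation $\sigma$ of $A/I$. Then*
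$$\varphi=\lambda\oplus\varphi',\qquad\psi=\lambda\oplus\psi',$$
*where $\operatorname{rank}\lambda(1)\le l$ and $\varphi',\psi'$ vanish on $I$.*

*Proof.* (a) Choose a projection $p'$ with $k\prec\operatorname{rank}p'\prec l$. Tensor it with approximately multiplicative, approximately isometric maps from $A/I$ to matrix algebras. The resulting maps are supported on projections of rank at most $l$. Saturation gives a homomorphism $\gamma$ such that, for a dense set of positive $a$, some $v$ satisfies $v^*v=p'$ and $v^*\gamma(a)v=\|a+I\|p'$. Hence $\gamma$ is $(I,k)$-large.

(b) Let $\mathcal E=\overline{\varphi(I)Mp}$. Its algebra of compact operators is the hereditary subalgebra generated by $\varphi(I)$, so $\mathcal E$ is countably generated. It is orthogonal to the copy of $\sigma$. The maps $\varphi$ and $\psi$ act in the same way on the sum $\mathcal E\oplus\ell^2(D)\subseteq Mp$.

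The map $K_0(I)\to K_0(D)\subseteq K$ factors through $K_0(A)$. By Lemma 1.1(c), the common action is therefore unitarily equivalent to a compact perturbation of $\sigma$.

Since $\sigma$ is quasidiagonal, the compact operators on this module have a quasicentral approximate unit of projections $P_n$. Viewed in $M$, these lie in $J_k$, asymptotically commute with $\varphi(A)$, and satisfy $P_n\varphi=P_n\psi$. They also act as an approximate unit on $\varphi(I)$. Saturation gives a projection $P$ of rank at most $l$ with these properties exactly. Put $\lambda=P\varphi$. •

## 3 The chain of ideals

From here through Section 7, fix a faithful morphism $\alpha:\mathrm{Cu}(A)\to\mathrm{Cu}(M)$. For a convex subgroup $J\subseteq K$, let
$$I_J=\{b\in A:\alpha[b^*b]\subseteq J\}.$$
These ideals form a chain $\mathcal L$ containing $0$ and $A$. If $\alpha=\mathrm{Cu}(\varphi)$, then $I_J=\varphi^{-1}(J)$.

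The assignment $J\mapsto I_J$ preserves intersections. It sends unions to closed unions, because $\alpha[(b^*b-\varepsilon)_+]$ is bounded by a member of $\alpha[b^*b]$. So for each $I\in\mathcal L$ there are a smallest subgroup $J(I)$ and a largest subgroup $J'(I)$ with $I_J=I$. The group $J(I)$ is countably generated as a convex subgroup. If $I\subsetneq I'$, then $J'(I)\subseteq J(I')$.

Passing to quotients, $\alpha$ induces a faithful morphism $\mathrm{Cu}(A/I_J)\to\mathrm{Cu}(M/J)$. In particular, it induces a homomorphism
$$\beta_I:K_0(A/I)\to K/J(I).$$
A *scale for $I$* is an element $k>0$ with $J(I)\subseteq J_k\subseteq J'(I)$. A *gap* is a pair of consecutive members of $\mathcal L$.

**LEMMA 3.1.** *(a) For every countable $S\subseteq J'(I)$, there is a scale $k$ for $I$ with $S\subseteq J_k^-$.*

*(b) If $I\subsetneq I'$ is a gap, then $J'(I)=J_k^-$ and $J(I')=J_k$ for some $k$.*

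*Proof.* (a) We may assume that $S$ includes generators of $J(I)$. By separability, there are positive $a_n\notin I$ such that every ideal properly containing $I$ contains some $a_n$. Choose $l_n\in\alpha[a_n]\setminus J'(I)$. Saturation gives $k>0$ with $|s|\prec k\prec l_n$ for all $s\in S$ and all $n$. Then $I_{J_k}=I$.

(b) No convex subgroup lies strictly between $J'(I)$ and $J(I')$. Take any positive $k$ in their difference. •

**LEMMA 3.2.** *Let $F$ be a finite set of matrices over $A$, and let $\delta>0$. Every finite subset of $\mathcal L$ is contained in a chain*
$$0=I_0\subsetneq I_1\subsetneq\dots\subsetneq I_m=A$$
*in $\mathcal L$ whose steps are all gaps or short. Here a step is called short if $A/I_i$ and $A/I_{i+1}$ have ample representations within $\delta$ of each other on $F$.*

*Proof.* The chain $\mathcal L$ is closed under intersections and closed unions. So it is compact in the order topology, and each function $I\mapsto\|a+I\|$ is continuous. A weighted sum of countably many such functions identifies $\mathcal L$ monotonically with a compact subset of $\mathbf R$.

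The algebras $A^+/I$ thus form a continuous field over $\mathcal L$, which is a quotient of $C(\mathcal L,A^+)$. Theorem 1.3 and a unital representation of $\mathcal O_2$ give ample representations $\sigma_I$ of $A/I$ such that each $I\mapsto\sigma_I(a)$ is norm continuous.

A compact subset of $\mathbf R$ can be divided into finitely many steps, each either a complementary interval or shorter than a prescribed length. Now use uniform continuity. •

## 4 Gaps

Fix a gap $I\subsetneq I'$, with $k$ as in Lemma 3.1(b). Write
$$\bar A=A/I,\qquad N=I'/I,\qquad\bar K=K/J_k^-.$$
Identify $J_k/J_k^-\subseteq\bar K$ with $\mathbf R$.

Consider any morphism $\chi:\mathrm{Cu}(\bar A)\to\mathrm{Cu}(M/J_k^-)$ which sends $\mathrm{Cu}(N)$ to intervals in $\mathbf R$. One is induced by $\alpha$. Others come from homomorphisms $\bar A\to M$ taking $N$ into $J_k$.

The map $x\mapsto\sup\chi(x)$ is a functional on $\mathrm{Cu}(N)$. Functionals correspond to lower semicontinuous 2-quasitraces [ERS, §4], which are traces on exact algebras ([Ha], [BlK, Remark 2.29]). So this functional is the dimension function $d_\tau$ of a lower semicontinuous trace $\tau$ on $N$. It is finite on the Pedersen ideal $\mathrm{Ped}(N)$. For the morphism induced by $\alpha$, the trace $\tau$ is faithful.

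A *lift* is a positive contraction $a\in M_n(\bar A)$ whose image $e(a)$ over $\bar A/N$ is a projection. The trace gives a Radon measure $\mu_a$ on $(0,1)$, by $g\mapsto\tau(g(a))$. For $0<s<1$, put
$$r_a^\chi(s)=\sup\chi[(a-s)_+]\in\bar K.$$
This supremum exists. Indeed, for $s<t<1$, choose $l$ between $\chi[(a-t)_+]$ and $\chi[(a-s)_+]$. The latter interval is then bounded by $l$ plus a real number.

Write $u=\chi[1]$. Comparison inside $C^*(1,a)$ gives
$$r_a^\chi(s)-r_a^\chi(t)=\mu_a((s,t]),\qquad r_a^\chi(s)+r_{1-a}^\chi(1-s)=nu.\tag{2}$$
The second equality holds when $\mu_a$ has no atom at $s$.

**LEMMA 4.1.** *(a) The composite $K_0(N)\to K_0(\bar A)\to\bar K$ is $\tau_*$. In particular, $\tau_*$ vanishes on the image of $K_1(\bar A/N)$.*

*(b) If $\chi$ and $\chi'$ give the same trace, there is a homomorphism $\Delta:K_0(\bar A/N)\to\bar K$ such that, for all lifts $a$ and all $s$,*
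$$r_a^\chi(s)-r_a^{\chi'}(s)=\Delta[e(a)].$$

*Proof.* Let $P=1_n\oplus0$. First let $x$ be a positive contraction with $h(x-P)=x-P$ for some positive contraction $h\in\mathrm{Ped}(N)$. Then $h$ commutes with $x$, and $x=P$ on the part of their joint spectrum where $h<1$. So for $0<s<t<1$,
$$[(xh-s)_+]+n[(s-h)_+]\le[(x-s)_+]\le[(xh-s)_+]+n[(t-h)_+].$$
With (2), this gives, for all but countably many $s$,
$$r_x^\chi(s)=nu+d_\tau((xh-s)_+)-n\,d_\tau((h-s)_+).\tag{3}$$

If $x$ is a projection, integration over $s$ yields
$$\chi[x]-nu=\tau(xh)-n\tau(h)=\tau(x-P).$$
Every element of $K_0(N)$ has the form $[x]-[P]$ for such an $x$. This proves (a).

For (b), the difference $\Delta(a)=r_a^\chi(s)-r_a^{\chi'}(s)$ is independent of $s$ by (2). It is additive on direct sums and invariant under unitary conjugation. Also $\Delta(a)+\Delta(1-a)=n(u-u')$ for $a\in M_n(\bar A)$, where $u'=\chi'[1]$.

If $\|a-b\|<\eta$, then $r_a(s+\eta)\le r_b(s)\le r_a(s-\eta)$ for both morphisms. Hence
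$$|\Delta(a)-\Delta(b)|\le\mu_a((s-\eta,s+\eta]).$$
Taking $s$ not an atom, we see that this real number tends to zero as $b\to a$.

Any lift $x$ of $P$ is a limit of elements $h_\nu^{1/2}xh_\nu^{1/2}+(1-h_\nu)P$, where $(h_\nu)$ is an approximate unit of $N$ whose members have local units in $\mathrm{Ped}(N)$. So (3) gives $\Delta(x)=n(u-u')$.

Finally, let $a,b\in M_n(\bar A)$ lift equivalent projections. After zeros are adjoined, $e(a)\oplus(1-e(b))$ is homotopic to $P$. Thus $a\oplus(1-b)$ is conjugate to a lift of $P$. It follows that $\Delta(a)+\Delta(1-b)=n(u-u')$, so $\Delta(a)=\Delta(b)$. Hence $\Delta$ passes to $K_0(\bar A/N)$. •

The next lemma combines Theorem 1.2(a) with the extension method of Spielberg [Sp] and Brown and Dadarlat [BD].

**LEMMA 4.2.** *Let $\tau$ be the trace induced by $\alpha$, and let $\sigma$ be ample for $\bar A/N$. There are a unital AF algebra $D_0$, a bounded trace identifying $K_0(D_0)$ with a divisible ordered subgroup of $\mathbf R$, and a faithful representation $\Phi$ of $\bar A$ on $\ell^2(D_0)$ such that $\Phi-\sigma$ takes compact values and $\Phi|_N$ is trace-preserving.*

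*Proof.* Choose positive contractions $b_n\in\mathrm{Ped}(N)$ generating $N$. Choose nonzero orthogonal projections $e_n\in\mathcal Q$ with $\sum\mathrm{tr}(e_n)d_\tau(b_n)<\infty$. The element $\sum2^{-n}b_n\otimes e_n$ generates a full hereditary subalgebra $N_0\subseteq N\otimes\mathcal Q$, on which $\tau\otimes\mathrm{tr}$ is bounded and faithful.

By Theorem 1.2(a), $N_0$ embeds in a simple unital AF algebra $C$, preserving a suitable multiple of its unique trace. Let $D_0$ be the AF algebra whose dimension group is the rational span of the trace values of $K_0(C)$, with the trace of $1_C$ as order unit [EHS]. By [E], $C$ embeds in $D_0$.

Brown's isomorphism $N\otimes\mathcal Q\otimes\mathcal K\cong N_0\otimes\mathcal K$ [Br] is implemented by a partial isometry in the linking algebra's stable multiplier algebra, so it preserves traces. We obtain a trace-preserving embedding $N\to D_0\otimes\mathcal K$. Its map on $K_0$ is $\tau_*$.

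This embedding extends to a representation $L$ of $\bar A$ on $\overline{N\ell^2(D_0)}$. By Lemma 4.1(a), Lemma 1.1(c) applies. Put $\Phi=U(L\oplus\sigma)U^*$. •

## 5 Quasidiagonality

Here we first meet the need to keep errors apart. The device is taken from Voiculescu's proof that quasidiagonality is homotopy invariant [V].

**PROPOSITION 5.1.** *For every $I\in\mathcal L$, the algebra $A/I$ is quasidiagonal.*

*Proof.* Fix a finite set $F$ of self-adjoint elements. For an ample representation $\sigma$ of $A/I$, put
$$c(I)=\inf_{(P_n)}\ \limsup_n\ \max_{a\in F}\|[P_n,\sigma(a)]\|,$$
where $(P_n)$ ranges over sequences of finite-rank projections tending strongly to $1$. By Voiculescu's theorem, this does not depend on $\sigma$. Clearly $c(A)=0$.

Take a chain as in Lemma 3.2 through the given ideal. We show that
$$c(I_i)\le\max\{c(I_{i+1}),\delta\}.$$
Then $c(I)\le\delta$, which suffices. Let $\sigma$ be ample for $A/I_{i+1}$ on $H$, and let $(P_n)$ be a sequence for which the displayed upper limit is $\eta$.

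*A gap.* Take $\Phi$ from Lemma 4.2. Represent $D_0$ faithfully with infinite multiplicity. Choose finite-rank projections $R_n\to1$ which asymptotically commute with $D_0$. Then $\Phi$ becomes an ample representation of $A/I_i$. The projections $R_n\otimes P_n$ asymptotically commute with $D_0\otimes\mathcal K$, so $c(I_i)\le\eta$.

*A short step.* Choose $\sigma$ and an ample representation $\pi$ of $A/I_i$ within $\delta$ of each other on $F$. Given a finite-dimensional $H_0\subseteq H$, choose a finite-rank positive contraction $f$ which is $1$ on $H_0$ and nearly commutes with $\pi(F)$ and $\sigma(F)$. Define an isometry $W:H\to H\oplus H$ by
$$W\xi=f^{1/2}\xi\oplus(1-f)^{1/2}\xi.$$
The operator $T_a=(\pi\oplus\sigma)(a)W-W\sigma(a)$ is compact. For a suitable $f$, its norm is at most $\delta+\varepsilon$ on $F$, with $\varepsilon>0$ arbitrary. With $Q_n=WP_nW^*$, we have
$$(1-Q_n)(\pi\oplus\sigma)(a)WP_n=W(1-P_n)\sigma(a)P_n+(1-Q_n)T_aP_n.$$
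The first term tends to zero $*$-strongly, and the second converges in norm to a compact operator. They are thus asymptotically orthogonal, and
$$\limsup_n\|[Q_n,(\pi\oplus\sigma)(a)]\|\le\max\{\eta,\delta+\varepsilon\}.$$
Moreover, $Q_n$ tends to the identity on $H_0\oplus0$.

There are unitaries $H\oplus H\to H$ which approximately intertwine $\pi\oplus\sigma$ with $\pi$ and send $\xi\oplus0$ close to $\xi$ for $\xi\in H_0$. To see this, approximate $\pi$ by a conjugate of $\pi\oplus\sigma^\infty$ and insert the extra copy of $\sigma$ far out. Transporting $Q_n$ by these unitaries gives $c(I_i)\le\max\{\eta,\delta\}$. •

With Lemmas 2.3(a) and 3.1(a), this gives the following.

**COROLLARY 5.2.** *If $I\in\mathcal L$ and $0<k\in J'(I)$, there is an $(I,k)$-large homomorphism $A/I\to J'(I)$.*

## 6 Uniqueness

**THEOREM 6.1.** *Homomorphisms $\varphi,\psi:A\to M$ with $\mathrm{Cu}(\varphi)=\mathrm{Cu}(\psi)$ are unitarily equivalent.*

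*Proof.* The maps have the same kernel, so we may assume that their common invariant $\alpha$ is faithful. It suffices to prove, for all such pairs, that
$$\varphi\oplus\gamma\sim\psi\oplus\gamma\quad\text{whenever }\mathrm{Cu}(\gamma)=\alpha.\tag{4}$$
Indeed, a separable subalgebra of $\mathcal Q_\omega$ commutes with a unital copy of $M_2$. Thus $\varphi\sim\varphi'\oplus\varphi'$ and $\psi\sim\psi'\oplus\psi'$. Doubling is injective on $\mathrm{Cu}(M)$, so $\mathrm{Cu}(\varphi')=\mathrm{Cu}(\psi')$. Applying (4) twice gives $\varphi'\oplus\varphi'\sim\psi'\oplus\varphi'\sim\psi'\oplus\psi'$.

Fix a finite set $F\subseteq A$ and $\delta>0$. Take a chain as in Lemma 3.2.

*Step 1: cutting.* We construct decompositions
$$\varphi=\varphi_0\oplus\dots\oplus\varphi_{m-1},\qquad\psi=\psi_0\oplus\dots\oplus\psi_{m-1},$$
where $\varphi_i,\psi_i$ are homomorphisms $A/I_i\to J'(I_{i+1})$. We arrange that the tails $\varphi^i=\bigoplus_{j\ge i}\varphi_j$ and $\psi^i=\bigoplus_{j\ge i}\psi_j$ agree on $K_0(A/I_i)$.

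Begin with $\varphi^0=\varphi$ and $\psi^0=\psi$. Suppose that $\varphi^i,\psi^i$ have been found and $i+1<m$. They are congruent to $\varphi,\psi$ modulo $J'(I_i)$. For a scale $k$ for $I_{i+1}$, they are therefore $(I_{i+1},k)$-large and map $I_{i+1}$ into $J_k$.

Apply Lemmas 2.1 and 2.3(b) to each map separately. This splits off summands $\varphi_i,\psi_i$ in $J'(I_{i+1})$ and leaves tails vanishing on $I_{i+1}$. Both tails induce $\beta_{I_{i+1}}$ modulo $J'(I_{i+1})$. So $y=\varphi^{i+1}_*-\psi^{i+1}_*$ takes values in $J'(I_{i+1})$.

The range of $y$ is countable. Lemma 3.1(a), Corollary 5.2 and Lemma 2.2(b) give homomorphisms $\theta,\theta^y:A/I_{i+1}\to J'(I_{i+1})$ whose maps on $K_0$ differ by $y$. By Lemma 2.2(a), we may move a summand $\theta^y$ from $\varphi^{i+1}$ to $\varphi_i$, and a summand $\theta$ from $\psi^{i+1}$ to $\psi_i$. The tails now agree on $K_0(A/I_{i+1})$.

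This completes the construction. Subtraction shows that $\varphi_i$ and $\psi_i$ agree on $K_0(A/I_i)$.

*Step 2: matching one piece.* We claim that there is a homomorphism $\theta_i:A/I_{i+1}\to J'(I_{i+1})$ such that a conjugate of $\varphi_i\oplus\theta_i$ is within $3\delta$ of $\psi_i\oplus\theta_i$ on $F$. For a short step, this follows from Corollary 5.2 and Lemma 2.2(c), applied to $A/I_i$.

For a gap, use the notation $\bar A,N,k,\tau$ of Section 4. The earlier pieces lie in $J_k^-$, and the later ones vanish on $N$. Hence $\varphi_i$ and $\psi_i$ both induce $\tau$ on $N$.

Let $b\in N$ be strictly positive, and let $N_n$ be the hereditary subalgebra generated by $(b-1/n)_+$. It has a local unit in $\mathrm{Ped}(N)$. By real rank zero and saturation, there is a projection $P\in J_k$ acting as a unit on $\varphi_i(N_n)$ and $\psi_i(N_n)$. Enlarge $P$ by an orthogonal projection of rank $k$.

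The unital extensions $N_n^+\to PMP\cong\mathcal Q_\omega$ then induce the same faithful trace. They agree on $K_0$, because the maps on $K_0(N_n)$ factor through $K_0(\bar A)$. Theorem 1.2(b) makes them unitarily equivalent. By saturation, we may conjugate so that $\varphi_i|_N=\psi_i|_N$.

Choose $\theta$ by Corollary 5.2, large over a scale for $I_{i+1}$ which exceeds the ranks of $\varphi_i(1)$ and $\psi_i(1)$. By Lemma 2.1, $\varphi_i\oplus\theta$ and $\psi_i\oplus\theta$ share a copy of an ample representation of $\bar A/N$. Lemma 2.3(b) gives
$$\varphi_i\oplus\theta=\lambda\oplus\varphi',\qquad\psi_i\oplus\theta=\lambda\oplus\psi',$$
where $\varphi',\psi'$ are homomorphisms of $\bar A/N$.

Put $x=\varphi'_*-\psi'_*$ on $K_0(\bar A/N)$. It vanishes on the image of $K_0(\bar A)$. For a lift $a$, we have in $\bar K$
$$r_a^\alpha(s)=r_a^\lambda(s)+(\varphi'_*-\theta_*+\varphi^{i+1}_*)[e(a)].$$
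The same formula holds with $\psi$ in place of $\varphi$. Hence $x$ takes values in $J_k^-$.

Since $J_k^-=J'(I_i)$, Lemma 3.1(a) shows that it has no countable cofinal subset. Lemmas 2.3(a) and 2.2(b) therefore give homomorphisms $\rho,\rho':\bar A/N\to J_k^-$ with $\rho'_*-\rho_*=x$.

We apply the exact case of Lemma 2.2(c) twice. First, $\varphi'\oplus\rho$ and $\psi'\oplus\rho'$ agree on $K_0(\bar A/N)$. So for a sufficiently large $\theta':\bar A/N\to J'(I_{i+1})$,
$$\varphi_i\oplus\theta\oplus\rho\oplus\theta'\sim\psi_i\oplus\theta\oplus\rho'\oplus\theta'.$$
Second, $\rho$ and $\rho'$ agree on $K_0(\bar A)$. The map $\psi_i\oplus\theta$ is injective on $\bar A$ modulo $J_k^-$, because $\theta$ is large and $\tau$ is faithful. So
$$\psi_i\oplus\theta\oplus\rho'\sim\psi_i\oplus\theta\oplus\rho.$$
Thus $\theta_i=\theta\oplus\rho\oplus\theta'$ proves the claim.

*Step 3: matching all pieces at once.* Removing summands in $J'(I_i)$ from $\gamma$ leaves it $(I_{i+1},k)$-large for every scale $k$ for $I_{i+1}$. Repeated use of Lemma 2.2(a) gives
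$$\gamma\sim\theta_0\oplus\dots\oplus\theta_{m-1}\oplus\gamma'.$$
Hence $\varphi\oplus\gamma\sim\bigoplus_i(\varphi_i\oplus\theta_i)\oplus\gamma'$, and likewise for $\psi$. Perform Step 2 in mutually orthogonal corners. The total error on $F$ is at most $3\delta$, whatever $m$ may be. Saturation gives (4). •

## 7 Existence

**THEOREM 7.1.** *Every morphism $\alpha:\mathrm{Cu}(A)\to\mathrm{Cu}(M)$ is induced by a homomorphism.*

*Proof.* Passing to a quotient, assume that $\alpha$ is faithful.

*Step 1: a finite problem.* Suppose we are given a finite set $F\subseteq A$, a tolerance $\varepsilon>0$, and finitely many triples $(a,s,t)$. Here $a$ is a positive contraction in a matrix algebra over $A$, and $0<s<t<1$. We shall find a $*$-preserving linear map $\varphi:A\to M$ of norm at most $3$ which is $\varepsilon$-multiplicative on $F$, sends $1$ within $\varepsilon$ of a projection of rank $\alpha[1]$, and satisfies
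$$[(\varphi(a)-t)_+]\le\alpha[(a-s)_+]\tag{5}$$
for each triple.

This suffices. Let $a$ range over a countable dense set and $s,t$ over the rationals. For each triple, fix a compact element between $\alpha[(a-s)_+]$ and $\alpha[(a-s/2)_+]$, and use it as the bound in (5). Saturation gives a homomorphism $\varphi$ with $\mathrm{Cu}(\varphi)\le\alpha$ and with equality at $[1]$.

For a positive contraction $a\in M_n(A)$ and $0<s<1$, choose $l$ between $\alpha[(s/2-a)_+]$ and $\alpha[(s-a)_+]$. Since $n[1]\le[a]+[(s/2-a)_+]$, we have
$$\alpha[(a-s)_+]+l\le n\alpha[1]\le[\varphi(a)]+l.$$
Cancel $l$ and let $s\to0$. This gives $\mathrm{Cu}(\varphi)=\alpha$.

*Step 2: the data.* For each triple, fix $s<s_1<s_0<s_2<t$. For an open interval $U\subseteq(0,1)$, let $I_a(U)$ be the least $I\in\mathcal L$ such that the spectrum of $a+I$ misses $U$.

Enlarge $F$ to contain $1$ and the matrices $a$. Take $\delta$ small compared with $\varepsilon$, the reciprocals of the nonzero norms in $F$, and the distances between the points just chosen. Take a chain as in Lemma 3.2 containing every $I_a((s_1,s_2))$, together with its immediate predecessor in $\mathcal L$ if it has one.

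For each $i$, lift $\beta_{I_i}$ to a homomorphism $b_i:K_0(A/I_i)\to K$. This is possible because $K\to K/J(I_i)$ is a map of rational vector spaces. Choose a scale $k_i$ for $I_i$.

For $0<i<m$, choose an $(I_i,k_i)$-large $\gamma_i':A/I_i\to J'(I_i)$. Put $\gamma_0'=\gamma_m'=0$, and set
$$\gamma_i=\gamma_i'\oplus\gamma_i',\qquad c_i=b_i-\gamma_{i*}.$$
Then $c_0$ is the map on $K_0(A)$ induced by $\alpha$, and $c_m=0$.

*Step 3: the pieces.* For $i<m$, we construct a $*$-preserving linear map $\varphi_i:A/I_i\to M$ of norm at most $3$, approximately multiplicative on $F$, with the following properties.

(i) $\varphi_i\equiv\gamma_{i+1}$ modulo $J_{k_{i+1}}$.

(ii) Let $a\in F$ be a positive contraction such that the spectrum of $a+I_i$ misses an interval $U\subseteq(0,1)$. Let $e$ be its spectral projection above $U$. Then the spectrum of $\varphi_i(a)$ misses the part of $U$ more than $\delta$ from its ends. Its spectral projection above that part has rank $(c_i-c_{i+1})[e]$.

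(iii) If the step is a gap, then $\varphi_i$ is a homomorphism, and in the notation of Section 4,
$$r_a^{\varphi_i}(s)+c_{i+1}[e(a)]=r_a^\alpha(s)\quad\text{for all lifts }a.$$

First consider a short step which is not a gap. Let $\pi,\sigma$ be the nearby ample representations of $A/I_i$ and $A/I_{i+1}$. The homomorphism $y=c_i-b_{i+1}$ takes values in $J(I_{i+1})\subseteq J_{k_{i+1}}$. Let $p$ have rank $k_{i+1}$, and represent $y$ by a Cuntz pair $(\rho,\pi)$ over $D=pMp$. Take a copy of $\sigma$ in $\gamma_{i+1}$, and put
$$\kappa=\rho-\pi,\qquad\varphi_i=\gamma_{i+1}+\iota\kappa.$$
Then (i) holds. By (1),
$$\varphi_i(ab)-\varphi_i(a)\varphi_i(b)=\iota\big((\pi-\sigma)(a)\kappa(b)+\kappa(a)(\pi-\sigma)(b)\big).$$
On $F$, this has norm at most $2\delta(\|a\|+\|b\|)$.

For (ii), note that $x+\sigma(a)\mapsto\iota(x)+\gamma_{i+1}(a)$ is a homomorphism on $D\otimes\mathcal K+\sigma(A)$. It sends $\kappa(a)+\sigma(a)$ to $\varphi_i(a)$. For $0\le v\le1$, put
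$$z_v=(1-v)\sigma(a)+v\pi(a).$$
The elements $\kappa(a)+z_v$ and $z_v$ stay within $\delta$ of $\rho(a)$ and $\pi(a)$, respectively. So both have the stated spectral gap. The difference class in $K_0(D)$ of their upper spectral projections is constant in $v$, and equals $y[e]$ at $v=1$. The rank in (ii) is therefore $(\gamma_{i+1*}+y)[e]=(c_i-c_{i+1})[e]$.

Now consider a gap, with the notation of Section 4 and with $D_0,\Phi$ from Lemma 4.2. A rational linear section $\mathbf R\to J_k$ is automatically positive. By Elliott's argument, its restriction to $K_0(D_0)$ is induced by a unital embedding $D_0\to pMp$, where $p$ generates $J_k$. Regard $\Phi$ as a representation over $pMp$, and take a copy of $\sigma$ in $\gamma'_{i+1}$. The homomorphism
$$\chi_1=\gamma'_{i+1}+\iota(\Phi-\sigma)$$
induces $\tau$ on $N$.

Lemma 4.1(b) gives $\Delta$ with $r_a^\alpha-r_a^{\chi_1}=\Delta[e(a)]$. Modulo $J_k$, we have $\Delta=b_{i+1}-\gamma'_{i+1*}$. So $\Delta-b_{i+1}+\gamma'_{i+1*}$ lifts to a homomorphism $z:K_0(\bar A/N)\to J_k$. The homomorphism
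$$\chi_2=\chi_1\oplus(\gamma'_{i+1})^z$$
satisfies (i) and (iii).

Applying (iii) to projections shows that $w=c_i-c_{i+1}-\chi_{2*}$ takes values in $J_k^-$. Its range is countable, so it lies in $J_l$ for some $l\prec k$. Also $\chi_2$ is injective on $\bar A$ modulo $J_k^-$, since $\gamma_{i+1}'$ is large and $\tau$ is faithful.

Apply Lemma 2.2(b) to $\bar A$, and put $\varphi_i=\chi_2^w$. This preserves (i) and (iii). It also gives $\varphi_{i*}=c_i-c_{i+1}$, and hence (ii).

*Step 4: verification.* Put $\varphi=\bigoplus_i\varphi_i$. By orthogonality, it satisfies the same norm and multiplicativity estimates as the pieces. By (ii) and telescoping, $\varphi(1)$ is close to a projection of rank $c_0[1]=\alpha[1]$.

Fix a triple, and write
$$I=I_a((s_1,s_2)),\qquad I^*=I_a((s,t)).$$
Then $I\subseteq I^*$. Let $e$ be the spectral projection of $a+I$ above $s_0$.

To prove (5), it is enough to find a quotient $K/J$ in which its left side is at most $l$ and its right side at least $l'$, for elements $l<l'$. Indeed, strict inequalities lift from $K/J$ to $K$. There are three cases.

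*Case 1: $I=0$.* By (ii), $[(\varphi(a)-s_0)_+]=c_0[e]=\alpha[(a-s_0)_+]$. This gives (5) directly.

*Case 2: $0\ne I\subsetneq I^*$.* Write $I=I_i$ and work modulo $J_{k_i}$. By (i), $\varphi$ becomes $\gamma_i\oplus\varphi_i\oplus\dots\oplus\varphi_{m-1}$. By (ii),
$$[(\varphi(a)-s_0)_+]=(\gamma_{i*}+c_i)[e]=b_i[e]=\alpha[(a-s_0)_+].$$
The spectrum of $a+I$ meets $(s,s_0)$ or $(s_0,t)$. In the first event, the right side of (5) is at least $b_i[e]+l$ for some $l>0$, since the induced morphism is faithful on $A/I$. In the second, the left side is at most $b_i[e]-l$ for some $l>0$, since $\gamma_i$ is injective modulo $J_{k_i}$. Either way, (5) follows.

*Case 3: $0\ne I=I^*$.* Choose nonnegative continuous functions $g_1,g_2$ which are nonzero exactly on $(s_1,s_2)$ and $(s,t)$. Choose $k$ with $\alpha[g_1(a)]\le k\le\alpha[g_2(a)]$. Then $k>0$ and
$$I_{J_k^-}\subsetneq I^*=I\subseteq I_{J_k}.$$
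So $I$ is the upper end of a gap, and this gap is a step $I_i\subsetneq I_{i+1}=I$ of our chain.

Work in its group $\bar K$. The pieces before $\varphi_i$ vanish there. By (ii), those after it contribute $c_{i+1}[e]$ above $s_2$. Let $f$ be $0$ on $[0,s]$, $1$ on $[t,1]$, and linear between. Applying (iii) to the lift $f(a)$ gives
$$\sup[(\varphi(a)-s_2)_+]=\sup\alpha[(a-s_2)_+].$$
By (2), the right side is smaller than $\sup\alpha[(a-s_1)_+]$ by a positive real number. This is because $\tau$ is faithful and the spectrum of $a+I_i$ meets $(s_1,s_2)$. Hence (5) holds. •

## 8 Arbitrary divisible dimension groups

Theorems 6.1 and 7.1 classify unital homomorphisms into the corner $\mathcal Q_\omega$ of $M$. We now pass to a general $B$ one coordinate at a time.

Let $B$ be as in Theorem A. By [E], $B\cong B\otimes\mathcal Q$. So $B$ is the closure of an increasing union of unital subalgebras $B_m$, each a finite direct sum of copies of $\mathcal Q$. There are conditional expectations $E_m:B\to B_m$ tending pointwise to the identity.

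Let $d_U$ denote the distance between unitary orbits. For a finite set $G$ of matrices over $A$, call a map *$(G,\delta)$-multiplicative* if its multiplicative defect on their entries is less than $\delta$. We abbreviate unital completely positive to ucp.

**PROPOSITION 8.1.** *For every finite $F\subseteq A$ and $\varepsilon>0$, there are $\delta>0$ and a finite set $G$ of positive contractions in matrix algebras over $A$, independent of $B$, with the following property. If $\varphi,\psi:A\to B$ are $(G,\delta)$-multiplicative ucp maps and*
$$d_U(\varphi(a),\psi(a))<\delta\qquad(a\in G),$$
*then some unitary conjugate of $\varphi$ is within $\varepsilon$ of $\psi$ on $F$.*

*Proof.* First take $B=\mathcal Q$. A sequence of counterexamples, with $\delta\to0$ and $G$ increasing to a dense set, gives two unital homomorphisms $A\to\mathcal Q_\omega$. They agree on $\mathrm{Cu}$ but are not unitarily equivalent, contrary to Theorem 6.1.

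For general $B$, use the $G$ and $\delta$ obtained for $\mathcal Q$ and $\varepsilon/2$. For large $m$, the maps $E_m\varphi$ and $E_m\psi$ satisfy the hypotheses inside $B_m$. Apply the first case to each summand of $B_m$. •

*Proof of Theorem A.* If $\mathrm{Cu}(\varphi)=\mathrm{Cu}(\psi)$, Theorem 1.4 gives $d_U(\varphi(a),\psi(a))=0$ for every positive matrix $a$. Uniqueness follows from Proposition 8.1.

Now let $\alpha:\mathrm{Cu}(A)\to\mathrm{Cu}(B)$ be a unital morphism. For each positive contraction $a\in M_n(A)$, Theorem 1.4 gives a positive contraction $x_a\in M_n(B)$ whose functional calculus induces the composite
$$\mathrm{Cu}(C[0,1])\to\mathrm{Cu}(A)\to\mathrm{Cu}(B)$$
determined by $a$ and $\alpha$. We claim that, for every $G$ and $\delta$, there is a $(G,\delta)$-multiplicative ucp map $\varphi:A\to B$ with $d_U(\varphi(a),x_a)<\delta$ for all $a\in G$.

Suppose not. For all large $m$, some coordinate map $\lambda_m:B_m\to\mathcal Q$ must then admit no $(G,\delta)$-multiplicative ucp map $\theta:A\to\mathcal Q$ with
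$$d_U(\theta(a),\lambda_mE_m(x_a))<\delta/2\qquad(a\in G).$$
Otherwise the direct sum over the coordinates would prove the claim.

The maps $\lambda_mE_m$ define a unital homomorphism $\Lambda:B\to\mathcal Q_\omega$. By Theorem 7.1, $\mathrm{Cu}(\Lambda)\alpha$ is induced by a unital homomorphism $\theta:A\to\mathcal Q_\omega$. Theorem 1.4 gives $d_U(\theta(a),\Lambda(x_a))=0$. Since $A$ is nuclear, $\theta$ lifts to a sequence of ucp maps $A\to\mathcal Q$. These contradict the choice of $\lambda_m$, which proves the claim.

Choose finite sets $F_n$ increasing to a dense subset of $A$. Let $(G_n,\delta_n)$ correspond to $(F_n,2^{-n})$ in Proposition 8.1. We may assume that $\delta_n$ decreases to zero, and that the $G_n$ increase to a dense set of positive contractions at every matrix size.

Apply the claim to $(G_n,\delta_n/2)$ to obtain maps $\varphi_n$. By Proposition 8.1, we can conjugate them successively so that $\varphi_{n+1}$ is within $2^{-n}$ of $\varphi_n$ on $F_n$. They converge to a unital homomorphism $\varphi$, with $d_U(\varphi(a),x_a)=0$ for $a\in\bigcup G_n$.

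Thus $\mathrm{Cu}(\varphi)$ and $\alpha$ agree on the classes $[(a-s)_+]$ for these $a$. Every element of $\mathrm{Cu}(A)$ is the supremum of an increasing sequence of such classes. Hence $\mathrm{Cu}(\varphi)=\alpha$. •

## 9 Consequences

In this section $B$ is a unital AF algebra with divisible dimension group. A homomorphism is injective exactly when it induces a faithful morphism. So Theorem A answers question (a) as follows.

**COROLLARY 9.1.** *The algebra $A$ embeds unitally in $B$ if and only if there is a faithful unital morphism $\mathrm{Cu}(A)\to\mathrm{Cu}(B)$.*

In real rank zero we return to the language of [H], without any AF assumption on the domain.

**COROLLARY 9.2.** *Suppose that $A$ has real rank zero.*

*(a) Approximate unitary equivalence classes of unital homomorphisms $A\to B$ correspond bijectively to unital positive homomorphisms $K_0(A)\to K_0(B)$. Embeddings correspond to those which kill the class of no nonzero projection.*

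*(b) Suppose that $A$ also has stable rank one. Then $A$ embeds unitally in the AF algebra $\widehat A$ with dimension group $K_0(A)\otimes\mathbf Q$. Every unital homomorphism from $A$ to any such $B$ factors through this embedding, uniquely, up to approximate unitary equivalence.*

*Proof.* (a) Every element of $\mathrm{Cu}(A)$ is the supremum of an increasing sequence of classes of projections, and these classes are compact. A positive homomorphism $\kappa$ therefore extends uniquely to a morphism, by $\sup_n[p_n]\mapsto\sup_n\kappa[p_n]$. Every nonzero ideal of $A$ contains a nonzero projection.

(b) The ordered group $K_0(A)$ has Riesz interpolation, so $K_0(A)\otimes\mathbf Q$ is a dimension group. By cancellation, the canonical map into it kills no nonzero projection. Every positive homomorphism from $K_0(A)$ to a divisible dimension group factors uniquely through this map. Apply (a) and [E]. •

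Taking $B=\mathcal Q$ in Proposition 8.1 gives a statement about matrices, with constants independent of their size.

**COROLLARY 9.3.** *Let $F,\varepsilon,G,\delta$ be as in Proposition 8.1, and let $\varphi,\psi:A\to M_d$ be $(G,\delta)$-multiplicative ucp maps. Suppose that, for each $a\in G$, the ordered eigenvalue lists of $\varphi(a)$ and $\psi(a)$ differ by less than $\delta$. Then, for some $r$, a unitary conjugate of $\varphi\otimes1_r$ is within $2\varepsilon$ of $\psi\otimes1_r$ on $F$.*

Blackadar and Kirchberg [BK] asked whether quasidiagonal approximations of an exact algebra can be replaced by an AF embedding. For our algebras, every system of approximations into $\mathcal Q$ already comes from a homomorphism into an AF algebra.

**COROLLARY 9.4.** *The image of every unital homomorphism $\varphi:A\to\mathcal Q_\omega$ lies in a separable AF subalgebra of $\mathcal Q_\omega$.*

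*Proof.* Since $A$ is separable, there is a countable divisible subgroup $K'\subseteq K_0(\mathcal Q_\omega)$ which contains $[1]$ and meets every interval $\mathrm{Cu}(\varphi)(x)$ cofinally. It is totally ordered, so it is the dimension group of a unital AF algebra $B$. The inclusion of $K'$ is induced by a unital embedding $j:B\to\mathcal Q_\omega$.

By cofinality, $x\mapsto\mathrm{Cu}(\varphi)(x)\cap K'$ is a unital morphism into $\mathrm{Cu}(B)$. Theorem A realizes it by a homomorphism $\psi:A\to B$. By Theorem 6.1, $\varphi$ is unitarily equivalent to $j\psi$. •

Divisibility was used to remove the Ext terms from the UCT and to reduce to copies of $\mathcal Q$. The results therefore do not cover codomains such as the anti-finite dimensional examples of [H]. The UCT hypothesis holds for all type I algebras and their inductive limits. It is automatic if every separable nuclear C\*-algebra satisfies the UCT.
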